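\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\coker}{coker}
\newcommand{\TAF}{\mathrm{TAF}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Otop}{\mathscr{O}^{\mathrm{top}}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
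\newcommand{\V}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Sub}{\mathscr{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}

\numberwithin{equation}{section}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[equation]{Claim}
\newtheorem{remark}[equation]{Remark}
\newenvironment{proofclaim}{\noindent\emph{Proof of the claim.}}{\hfill$\blacksquare$\par\medskip}

\begin{document}
\title{Lurie's sheaves are unique up to an \'etale cohomology class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lurie's theorem attaches a sheaf of $\E_\infty$-rings to a versal family of one-dimensional $p$-divisible groups. We determine the moduli space of all such sheaves, at every height and every prime, when the family attains its maximal height on each component. It is a $3$-type whose components form a third \'etale cohomology group. As a consequence, the sheaves defining topological automorphic forms for hermitian spaces are unique up to homotopy at heights at most three, and have infinitely many exotic forms at height four. The proof shows that $\E_\infty$-maps out of the affine sections of these sheaves are controlled by a single $K(1)$-local power operation.
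\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The various constructions of topological modular forms agree because the sheaf behind them is determined, up to homotopy, by its homotopy groups and formal groups; see Davies \cite{Dav21}. Above height two, elliptic curves give way to $p$-divisible groups, and the analogous sheaves come from a theorem of Lurie. This is how Behrens and Lawson define the theories $\TAF$ of \emph{topological automorphic forms} \cite{BL}. One would like to know how much of the outcome is forced.
\begin{center}
\emph{Is Lurie's sheaf the only one, and if not, what are the others?}
\end{center}
Let us make this precise. Fix a prime $p$ and a perfect field $\kappa$ of characteristic $p$.

\begin{mydef}
Let $X$ be a quasi-compact separated $p$-adic formal Deligne--Mumford stack which is smooth over $W(\kappa)$, and let $\G$ be a $p$-divisible group on $X$ of dimension one and height $n$. We call $(X,\G)$ a \emph{versal family} if the map from $X$ to the moduli stack of $p$-divisible groups is formally \'etale. It is \emph{full} if each connected component of $X$ has a point at which the formal group $\widehat\G$ has height $n$.

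Write $\U$ for the affine \'etale site of $X$. A \emph{realisation} of $(X,\G)$ is a presheaf $\OO$ of $\E_\infty$-rings on $\U$ with even and weakly $2$-periodic values, together with
\begin{enumerate}
\item natural isomorphisms of rings $\pi_0\OO(\Spf R)\simeq R$, and
\item natural isomorphisms between the Quillen formal group of $\OO(\Spf R)$ and $\widehat\G_R$.
\end{enumerate}
The space of realisations is denoted by $\ZZ(X)$.
\end{mydef}

Lurie's theorem provides a point $\Otop$ of $\ZZ(X)$; see \cite[Th.8.1.4]{BL} for the statement and \cite{Ell2,Dav20} for its proof. Some accounts add that $\ZZ(X)$ is connected \cite[Th.9]{Law08}, \cite[Th.5.1]{Law10}, while others assert only that it has a preferred base point \cite[Th.4.7]{Goe}.

The answer involves one sheaf on the special fibre $X_0$ of $X$, the $p$-adic \'etale sheaf
\[\FF=\mathcal{H}om(\G,\Q_p/\Z_p).\]
At a geometric point where $\widehat\G$ has height $t$, its stalk is the dual of the Tate module of $\G$, and is free of rank $n-t$ over $\Z_p$.

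\begin{theoremalph}\label{A}
For every full versal family $(X,\G)$, of any height and at any prime, there is an equivalence of pointed spaces
\[\ZZ(X)\simeq\Omega^\infty\big(R\Gamma(X_0,\FF)[3]\big).\]
In particular, realisations are classified up to homotopy by $H^3(X_0,\FF)$. The group $\pi_i\ZZ(X)$ is $H^{3-i}(X_0,\FF)$ for $i\leq3$ and vanishes for $i>3$.
\end{theoremalph}

Uniqueness for modular curves is therefore an accident of dimension: a curve in characteristic $p$ has no room for a third $p$-adic cohomology group. The accident does not persist.

\begin{theoremalph}\label{B}
Let $X$ be the $p$-completion of the Shimura variety attached in \cite{BL} to a hermitian space of signature $(1,n-1)$ over an imaginary quadratic field in which $p$ splits, with neat level away from $p$.
\begin{enumerate}
\item If $n\leq3$, then the sheaf defining $\TAF$ is unique up to homotopy.
\item If $n=4$, then $X$ has infinitely many inequivalent realisations.
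\item For every $n\geq4$, some full open formal subscheme of $X$ has infinitely many inequivalent realisations.
\end{enumerate}
\end{theoremalph}

So the connectedness clause in Lurie's theorem is false, even for Shimura varieties. Behind Theorem \ref{A} lies a calculation of mapping spaces. Call an $\E_\infty$-ring $C$ \emph{admissible} if it is even, weakly $2$-periodic, $p$-complete and Landweber exact. The ring $C^\ord=\pi_0L_{K(1)}C$ then carries the power operation $\psi$, a lift of Frobenius.

\begin{theoremalph}\label{C}
Let $A$ be the value at an affine of a realisation of a full versal family of height $n$. Let $C$ be admissible, and let $\phi\colon A\to C$ be a map of homotopy commutative ring spectra.
\begin{enumerate}
\item The map $\phi$ lifts to a map of $\E_\infty$-rings if and only if $A^\ord\to C^\ord$ commutes with $\psi$.
\item In that case the lift is unique up to homotopy, and the space of lifts is equivalent to $\Omega^\infty\big(R\Gamma(\Spec\pi_0C/p,\FF)[2]\big)$.
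\item The condition in part 1 always holds if $C^\ord\to(L_{K(n)}C)^\ord$ is injective.
\end{enumerate}
\end{theoremalph}

For example, if $X$ and $X'$ are affine full versal families of the same height, then every homotopy ring map $\Otop(X)\to\Otop(X')$ is $\E_\infty$, in one way up to homotopy. This is a version of the Goerss--Hopkins--Miller theorem \cite{GH} for rings which are neither local nor $K(n)$-local.

The closest earlier work concerns heights at most two. Uniqueness for elliptic cohomology is treated in \cite{Dav21}, following Behrens \cite{Beh}, and \cite{Dav23} contains partial results on higher uniqueness. That the moduli space need not be contractible is noted in \cite[Rmk.7.0.2]{Ell2} and was explained by Lawson. Lawson and Naumann \cite{LN} reduced a realisation problem at height two to a condition on $\psi$. From these papers we take the chromatic induction and the idea of identifying $\psi$ at the points of maximal height. The components in Theorem \ref{C} need not be contractible, even $K(1)$-locally, so we cannot glue by discreteness as in \cite{Dav21}; we use gerbes instead.

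Our $K(t)$-local obstruction theory is that of Rezk \cite{Rez13}, who made calculations with it at heights at most two; see also Balderrama \cite{Bal}. The shape of the answer is suggested by the chromatic Fourier transform and Nullstellensatz \cite{BCSY,BSY}, though we use neither. What gives access to all heights is the observation that Frobenius, being natural for isogenies, supplies a chain homotopy on the complex of obstructions.

\subsection*{Outline}
In \S\ref{reform} we reduce Theorem \ref{A} to a local statement about mapping spaces, Theorem \ref{main}. The necessary descent is set up in \S\ref{descent}, and Theorems \ref{main} and \ref{C} are proved in \S\ref{proof}. Two algebraic inputs are postponed: \S\ref{power} shows that $\psi$ determines all other power operations, and \S\ref{isog} calculates the obstruction groups. Theorem \ref{B} is proved in \S\ref{count}.

\subsection*{Conventions}
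We use the language of \cite{HTT,HA}. For an even weakly $2$-periodic ring $C$, write $C_0=\pi_0C$, $\omega=\pi_2C$, and $I_t=(p,v_1,\dots,v_{t-1})\subseteq C_0$. Regular sequences may generate the unit ideal. A ring is \emph{split} if each of its faithfully flat \'etale algebras has a retraction. We use the pro-\'etale site and w-contractible rings of \cite{BS}; such rings are split and form a basis of the site.

We identify $p$-divisible groups over a complete ring with compatible systems over its discrete quotients. \emph{Rigidity} means that a homomorphism of $p$-divisible groups, over a ring in which $p$ is nilpotent, is determined by its reduction modulo a nilpotent ideal \cite[Lm.1.1.3]{Katz}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A reformulation}\label{reform}

Fix a full versal family $(X,\G)$ of height $n$ and an object $U=\Spf R$ of $\U$. The completed local rings of $R$ are universal deformation rings. Hence $p,v_1,v_2,\dots$ is a regular sequence in $R$, the ring $R/I_t$ is smooth over $\kappa$ for $t\leq n$, and $I_{n+1}=R$; see \cite[\S7--8]{BL}. In particular, the values of a realisation are admissible.

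Let $A$ be the value of a realisation at $U$, and let $C$ be admissible. By Landweber exactness and the absence of phantom maps \cite[\S2]{HS}, a homotopy ring map $\phi\colon A\to C$ is the same as a pair $(f,\alpha)$, where $f\colon R\to C_0$ is a ring map and $\alpha$ identifies $f^*\widehat\G$ with the formal group of $C$. With $\phi$ fixed, write
\[\Lift(C)\subseteq\Map_{\E_\infty}(A,C)\]
for the union of the components inducing $\phi$. We use the same notation for admissible $\E_\infty$-$C$-algebras, and often write $\G$ for $f^*\G$.

\paragraph{(Completions and \'etale extensions)}
Derived and classical completion along an initial segment of a regular sequence agree, and they preserve the regularity of the whole sequence. Thus $C^\wedge_{I_t}$ and $L_{K(t)}C=C[v_t^{-1}]^\wedge_{I_t}$ are admissible, with the evident homotopy groups. Call $C$ \emph{$t$-complete} if $C_0$ is $I_t$-adically complete, and in that case put $\overline C=C_0/I_t$.

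If $C$ is $t$-complete and $S$ is an ind-\'etale $\overline C$-algebra, there is a $t$-complete admissible $C$-algebra $C_S$ with $\overline{C_S}=S$, such that
\begin{equation}\label{etale}
\Map_C(C_S,B)\simeq\Hom_{\overline C}(S,B_0/I_t)
\end{equation}
for all $t$-complete admissible $C$-algebras $B$. Indeed, for \'etale $S$ one lifts $S$ to an \'etale $C_0$-algebra \cite[Tag 04D1]{Stacks}, realises the lift \cite[\S7.5]{HA}, and completes. In general one takes a completed filtered colimit. The functor $S\mapsto C_S$ satisfies hyperdescent, as one checks modulo $I_t$ by faithfully flat descent. If $S$ is faithfully flat, then $C_0\to\pi_0C_S$ is injective, and remains so modulo $p$.

\paragraph{(The canonical Frobenius)}
Over $R^\ord=R[v_1^{-1}]^\wedge_p$, the subgroup $\widehat\G[p]$ lifts the kernel of Frobenius. So $\G/\widehat\G[p]$ is a deformation of the Frobenius twist of $\G$ modulo $p$. By versality it is the pullback of $\G$ along a unique Frobenius lift $\psi_\can$ of $R^\ord$.

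\begin{lemma}\label{criterion}
Let $S$ be a $p$-complete ring with a Frobenius lift $\psi$, and let $h\colon R^\ord\to S$ be a ring map. Then $\psi h=h\psi_\can$ if and only if the relative Frobenius of $h^*\G$ modulo $p$ lifts to a homomorphism $h^*\G\to\psi^*h^*\G$.
\end{lemma}

\begin{proof}
One direction follows from the definition of $\psi_\can$. Conversely, a lift is an isogeny whose kernel is infinitesimal modulo $p$ and of order $p$. This kernel lies in $h^*\widehat\G[p]$, and so equals it. Hence $\psi h$ and $h\psi_\can$ classify the same deformation, and they agree by versality.
\end{proof}

The next statement is proved in \S\ref{power}.

\begin{prop}\label{topheight}
Let $C$ be admissible with $C^\ord\to(L_{K(n)}C)^\ord$ injective. For every pair $(f,\alpha)$ as above, the induced map $f\colon R^\ord\to C^\ord$ satisfies $\psi f=f\psi_\can$.
\end{prop}

\begin{cor}\label{canonical}
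For every realisation $\OO$ and every $U$ in $\U$, the operation $\psi$ on $\OO(U)^\ord$ is $\psi_\can$.
\end{cor}

\begin{proof}
We may assume that $U$ is connected and nonempty, so that $R/p$ is a domain. If $U$ has a point of height $n$, then $R/p$ injects into its $I_n$-adic completion, and Proposition \ref{topheight} applies to $C=\OO(U)$.

For a map $U'\to U$ of nonempty connected objects, the statements for $U$ and $U'$ are equivalent. Indeed, the induced map on ordinary loci is injective on functions, and Frobenius lifts extend uniquely along \'etale maps. Each component of $X_0$ is irreducible, so any two such objects over it receive maps from a third. As $X$ is full, we are done.
\end{proof}

This is the only place where fullness is used.

\paragraph{(Two maps to a Lie algebra)}
We recall Grothendieck--Messing theory for split square-zero extensions \cite[Ch.V]{Mes}. Let $\HH$ be a $p$-divisible group over a ring $S$ in which $p$ is nilpotent, and let $M$ be an $S$-module. Deformations of $\HH$ to $S\oplus M$ are classified, naturally in $(S,M)$, by elements
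\begin{equation}\label{GM}
\xi\in\Lie(\HH^\vee)\otimes\Lie(\HH)\otimes M.
\end{equation}
A homomorphism $\Phi\colon\HH\to\HH'$ lifts to the deformations $\xi,\xi'$ if and only if $\Phi_*\xi=\Phi^*\xi'$ in $\Lie(\HH^\vee)\otimes\Lie(\HH')\otimes M$. The same holds for complete rings and modules by passage to the limit.

Put $\T=\Lie(\G^\vee)$, a vector bundle of rank $n-1$, and $\T_C=\T\otimes_RC_0$. Write $\FF(C)$ for the sections of $\FF$ over $C_0/p$. There are homomorphisms, natural in $C$,
\[\pi_2\Lift(C)\xrightarrow{\ \delta\ }\T_C\xleftarrow{\ \ell\ }\FF(C).\]
An element on the left gives a map $A\to C^{S^2}$, hence a ring map $R\to C_0\oplus\omega$ and a deformation of $\G$. Its image under $\delta$ is the class (\ref{GM}), where we use $\alpha$ to trivialise $\Lie(\G)\otimes\omega$. This is unaffected by moving the base point along a path. An element $\lambda$ on the right lifts uniquely to a map $\G\to\Q_p/\Z_p$ over $C_0$. We let $\ell(\lambda)$ be the image of the standard generator of $\Lie(\mu_{p^\infty})$ under the dual map $\mu_{p^\infty}\to\G^\vee$.

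\begin{mydef}
We call $C$ \emph{good} if $\Lift(C)$ is a connected space whose only nonzero homotopy group is $\pi_2$, and $\delta$ and $\ell$ are injective with the same image.
\end{mydef}

\begin{theorem}\label{main}
Let $C$ be admissible and $t$-complete for some $t\geq1$, and let $\phi\colon A\to C$ be a homotopy ring map commuting with $\psi$. If $\overline C$ is split, then $C$ is good.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A} from Theorem \ref{main}]
Let $\V$ be the category of pro-objects of $\U$, subject to the usual cardinality bound. It is a basis for the pro-\'etale site of $X_0$. Realisations on $\U$ and on $\V$ are equivalent notions, by restriction and $p$-completed left Kan extension, as one sees on homotopy groups. For $V$ in $\V$, let $\ZZ'(V)$ be the space of realisations on $\V_{/V}$ with $\psi=\psi_\can$.

Every realisation is a hypersheaf. Conversely, a hypersheaf of $\E_\infty$-rings which is locally a realisation, with compatible identifications, is a realisation. Both statements hold because the descent spectral sequence of a hypercover in $\V$ is concentrated on its zero line, by descent for the line bundles $\omega^{\otimes j}$. The condition on $\psi$ is also local. Thus $\ZZ'$ is a hypersheaf of spaces, pointed by $\Otop$. By Corollary \ref{canonical}, its space of global sections is $\ZZ(X)$.

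Let $V$ be w-contractible and let $\OO$ be a point of $\ZZ'(V)$. Choose a map $V\to U$ with $U$ in $\U$, and put $A=\Otop(U)$. The given identifications define a homotopy ring map $A\to\OO(V)$ commuting with $\psi$. Evaluation at $V$ gives a map
\[\{\text{paths from $\Otop|_V$ to $\OO$ in $\ZZ'(V)$}\}\longrightarrow\Lift(\OO(V)).\]
Its fibres are spaces of natural transformations of $A$-algebras which induce the identity on $\pi_0$. By (\ref{etale}), all the spaces $\Map_A(\Otop(W),\OO(W'))$ are discrete. These fibres are therefore contractible; see \cite[\S2]{Dav21}.

Theorem \ref{main} now shows that $\ZZ'(V)$ is a $K(\FF(V),3)$. The identification of $\pi_3$ with $\FF(V)$ takes place inside the sections of $\T$, so it is independent of $U$ and natural in $V$. A pointed hypersheaf with a single homotopy sheaf in degree three is an Eilenberg--Mac~Lane object \cite[Pr.7.2.2.12]{HTT}. Hence $\ZZ'\simeq K(\FF,3)$, and we take global sections.
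\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cohomology and descent}\label{descent}

The functor $\FF_m=\mathcal{H}om(\G[p^m],\Z/p^m)$ is represented by an \'etale scheme over the base, since Weil restriction along a finite flat map preserves \'etale schemes. On geometric points, we see that the transition maps are surjective and that $0\to\FF_m\to\FF_{m+1}\to\FF_1\to0$ is exact. Therefore
\[R\Gamma(-,\FF)=\lim_mR\Gamma_\et(-,\FF_m)\]
is derived $p$-complete, with reduction $R\Gamma_\et(-,\FF_1)$ modulo $p$.

In characteristic $p$ we have $\T=\mathcal{H}om(\G[p],\G_a)$. The Frobenius of $\G_a$ induces a $p$-linear operator $F$ on $\T$, whose linearisation is invertible exactly on the ordinary locus. There is an Artin--Schreier sequence of \'etale sheaves
\begin{equation}\label{AS}
0\to\FF_1\to\T\xrightarrow{F-1}\T\to0.
\end{equation}

\begin{lemma}\label{cohomology}
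Let $S$ be an $\F_p$-algebra with a map $\Spec S\to X_0$.
\begin{enumerate}
\item The groups $H^i(S,\FF)$ vanish for $i\geq2$. If $S$ is split, they vanish for $i\geq1$, and every quotient of $S$ is split.
\item If $S$ is complete along a finitely generated ideal $J$, then $R\Gamma(S,\FF)\simeq R\Gamma(S/J,\FF)$.
\item If $v\in S$ is a nonzero divisor and $\widehat S$ is the $v$-adic completion, there is a fibre sequence
\[R\Gamma(S,\FF)\to R\Gamma(S[v^{-1}],\FF)\oplus R\Gamma(\widehat S,\FF)\to R\Gamma(\widehat S[v^{-1}],\FF).\]
\end{enumerate}
\end{lemma}

\begin{proof}
By derived Nakayama, the cohomological statements can be checked for $\FF_1$. Its cohomology is computed by the two-term complex $F-1\colon\T(S)\to\T(S)$. The differential is surjective if $S$ is split. Part 2 holds as $F-1$ is bijective on $J\T(S)$. Part 3 follows by tensoring $\T$ with the exact sequence
\[0\to S\to S[v^{-1}]\oplus\widehat S\to\widehat S[v^{-1}]\to0.\]
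Finally, an \'etale cover of a quotient $S/J$ lifts to an \'etale $S$-algebra. This becomes a cover after adding finitely many factors $S[a^{-1}]$ with $a\in J$. A retraction of the latter reduces to one of the original cover.
\end{proof}

\begin{lemma}\label{gerbe}
Let $C$ be admissible and $t$-complete, with a homotopy ring map from $A$. Suppose that $C_S$ is good for every w-contractible ind-\'etale $\overline C$-algebra $S$. Then $\Lift(C)$ is nonempty and connected, and a choice of base point gives an equivalence
\[\Lift(C)\simeq\Omega^\infty\big(R\Gamma(\overline C,\FF)[2]\big).\]
This is natural for maps between such rings $C$. The maps $\delta$ and $\ell$ are injective, and they induce the resulting isomorphism $\pi_2\Lift(C)\simeq\FF(C)$.
\end{lemma}

\begin{proof}
The functor $S\mapsto\Map_{\E_\infty}(A,C_S)$ is a hypersheaf on the pro-\'etale site of $\overline C$. So is $S\mapsto\Lift(C_S)$, because equality of pairs $(f,\alpha)$ can be checked after an injective ring map. By hypothesis and Lemma \ref{cohomology}(2), the latter is a $2$-gerbe banded by $\FF$. Its class lies in $H^3(\overline C,\FF)=0$, so it has a section, and this identifies it with $K(\FF,2)$. Connectedness follows from $H^2(\overline C,\FF)=0$. A map of rings induces a map of gerbes, which respects the bands since $\delta$ and $\ell$ are natural. The last assertion can be checked on a w-contractible cover.
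\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The proof of Theorem \ref{main}}\label{proof}

Fix $\phi\colon A\to C$ commuting with $\psi$. This condition is inherited by all admissible $\E_\infty$-$C$-algebras. We first treat a single chromatic layer, and then assemble the layers from the top down.

\paragraph{($K(t)$-local case)}
Suppose that $C$ is $K(t)$-local, with $1\leq t\leq n$, and that $\overline C$ is split. Let $E$ be the Lubin--Tate theory of the Honda formal group of height $t$ over $\F_p$, and let $\m=I_t\subseteq E_0$. By Lazard's theorem, isomorphisms between two formal groups of height $t$ are classified by a tower of finite \'etale covers. So the formal group over $\overline C$ is isomorphic to the Honda formal group. The universal property of $E$ \cite[Th.5.0.2]{Ell2} then gives an $\E_\infty$-map $E\to C$.

Put $D=L_{K(t)}(E\otimes A)$. The ring $\pi_0(E\otimes A)$ is flat over $E_0$ and classifies isomorphisms between the formal groups of $E$ and $A$. Its $\m$-adic completion is $D_0$. Consequently $D$ is admissible, $D_0/\m$ is ind-\'etale over the smooth $\kappa$-algebra $(R/I_t)[v_t^{-1}]$, and $\phi$ corresponds to an $E_0$-algebra map
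\[g\colon D_0\to C_0.\]
The space $\Lift(C)$ is the space of $\E_\infty$-$E$-algebra maps $D\to C$ which induce $g$.

Choose a simplicial $K(t)$-local $E$-algebra $B_\bullet$ over $D$ as follows; compare \cite[\S7.2.1]{HA}. Obtain $B_a$ from the $a$th latching object by freely adjoining a generator of degree zero for each element of $\pi_0$ of the $a$th matching object. Each $B_a$ is then free on generators of degree zero. It is therefore even, and $\pi_0B_a$ is a completed polynomial ring over $E_0$ \cite{Str}. Inductively, the matching objects are even and the matching maps are surjective on homotopy groups. Hence $\pi_*B_\bullet\to\pi_*D$ is a simplicial resolution, and $|B_\bullet|\simeq D$.

Let $Y^a\subseteq\Map_E(B_a,C)$ consist of the maps inducing the composite $\pi_0B_a\to D_0\to C_0$. Then $\Lift(C)\simeq\Tot Y^\bullet$. We prove the following in \S\ref{isog}.

\begin{prop}\label{cohomotopy}
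The spaces $Y^a$ are nonempty and connected, and their odd homotopy groups vanish. The group $H^s(\pi_qY^\bullet)$ vanishes unless $(s,q)=(0,2)$. The maps
\[H^0(\pi_2Y^\bullet)\xrightarrow{\ \delta\ }\T_C\xleftarrow{\ \ell\ }\FF(C)\]
are injective with the same image.
\end{prop}

Consider the tower $\Tot\tau_{\leq q}Y^\bullet$, whose limit is $\Lift(C)$. Its stage $q=2$ is nonempty since $H^3(\pi_2Y^\bullet)=0$, and it is then a $K(H^0(\pi_2Y^\bullet),2)$. For $q>2$, the cosimplicial groups $\pi_qY^\bullet$ are acyclic, so the later maps in the tower are equivalences. Thus $C$ is good.

It follows that Lemma \ref{gerbe} applies to every $K(t)$-local admissible algebra, whether or not its reduction is split.

\paragraph{(Transchromatic compatibility)}
We prove Theorem \ref{main} by descending induction on $t$. If $t>n$, then $C=0$ and there is nothing to prove. Let $t\leq n$, and let $C$ be $t$-complete with $S=\overline C$ split. Line bundles on $S$ are trivial, so we may regard $v=v_t$ as a nonzero divisor in $S$. Put
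\[C'=L_{K(t)}C,\qquad C''=C^\wedge_{I_{t+1}},\qquad C'''=L_{K(t)}C''.\]
The reductions modulo $I_t$ of their zeroth homotopy rings are $S[v^{-1}]$, $\widehat S$ and $\widehat S[v^{-1}]$. The map $C\to C'\times_{C'''}C''$ is an equivalence, as one checks modulo $I_t$. Since $C'''$ is even, $C_0$ injects into $C_0'\times C_0''$. Hence
\begin{equation}\label{fracture}
\Lift(C)\simeq\Lift(C')\underset{\Lift(C''')}{\times}\Lift(C'').
\end{equation}

The ring $C''$ is $(t+1)$-complete, and $C''_0/I_{t+1}=S/v$ is split. So $C''$ is good by induction. By the $K(t)$-local case, the spaces $\Lift(C')$ and $\Lift(C''')$ are nonempty, connected and $2$-truncated. Their second homotopy groups are $\FF(C')$ and $\FF(C''')$, and the map between their fundamental groups is
\begin{equation}\label{piOne}
H^1(S[v^{-1}],\FF)\to H^1(\widehat S[v^{-1}],\FF).
\end{equation}
By Lemma \ref{cohomology}, the higher cohomology of $\FF$ vanishes on both $S$ and $\widehat S$. Part 3 of that lemma then shows that (\ref{piOne}) is bijective, and that
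\[0\to\FF(C)\to\FF(C')\oplus\FF(C'')\to\FF(C''')\to0\]
is exact. The Mayer--Vietoris sequence of (\ref{fracture}) now shows that $\Lift(C)$ is nonempty and is a $K(\FF(C),2)$. This identification is induced by $\delta$ and $\ell$, since they are natural and $\T_C$ injects into $\T_{C'}\oplus\T_{C''}$. Therefore $C$ is good. \qed

\begin{proof}[Proof of Theorem \ref{C}]
Every map of $\E_\infty$-rings commutes with $\psi$. The converse and part 2 follow from Theorem \ref{main} and Lemma \ref{gerbe}, both with $t=1$. Part 3 follows from Proposition \ref{topheight} and Corollary \ref{canonical}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Compatibility of power operations}\label{power}

Keep $E$ and $\m$ as above. Unadorned tensor products with the rings $\Sub_k$ below are taken over $E_0$. We recall the following facts, due to Ando, Hopkins, Strickland and Rezk \cite{AHS}, \cite[Th.1.1]{Str}, \cite[Th.B]{Rez09}.

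\begin{enumerate}
\item[(P1)] The ring $\Sub_k=E^0B\Sigma_{p^k}/(\text{transfers})$ is local, with residue field $\F_p$, and is finite free over $E_0$. It classifies the subgroups of order $p^k$ of the formal group of $E$.
\item[(P2)] A $K(t)$-local $\E_\infty$-$E$-algebra $B$ has natural ring maps $P_k\colon B_0\to B_0\otimes\Sub_k$. On $E_0$, the map $P_k$ classifies the quotient by the universal subgroup. On $E^0\mathbf{CP}^\infty$ it is the quotient isogeny. The $P_k$ compose as these isogenies do.
\item[(P3)] Following $P_1$ by the map $\Sub_1\to E_0/p$ which classifies the kernel of Frobenius gives the $p$th power map $B_0\to B_0/p$.
\end{enumerate}

We write $\Sub_{\underline k}$, for $\underline k=(k_1,\dots,k_m)$, for the ring classifying chains of isogenies of degrees $p^{k_1},\dots,p^{k_m}$. It is again local, with residue field $\F_p$, and finite free over $E_0$.

For an admissible $K(1)$-local ring, the cohomology of $B\Sigma_p$ modulo transfers is just the coefficient ring, and the corresponding operation is $\psi$. So localisation defines an $E_0$-algebra map $c\colon\Sub_1\to E^\ord$. It classifies the subgroup lifting the kernel of Frobenius \cite[\S2]{LN}. If $B$ is an admissible $K(t)$-local $E$-algebra, then $c$ extends to a $B_0$-linear map
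\[c_B\colon B_0\otimes\Sub_1\to B^\ord.\]
By naturality, $c_BP_1$ is the restriction of $\psi$ to $B_0$.

\begin{proof}[Proof of Proposition \ref{topheight}]
The conclusion may be checked after an $\E_\infty$-map $C\to C'$ for which $C^\ord\to(C')^\ord$ is injective. So we may assume that $C$ is $K(n)$-local. Passing to $C_S$ for a w-contractible cover $S$ of $\overline C$, we may further assume that $C$ is an $E$-algebra, where now $t=n$.

Let $\HH$ be the $p$-divisible group over $E_0$ associated with the universal formal group. Modulo each power of $I_n$, the group $f^*\G$ is connected, so it coincides with its formal group. Hence $f^*\G$ is the base change of $\HH$. Now base change the universal isogeny $\HH\to P_1^*\HH$ along $c$. We obtain a lift $\HH\to\psi^*\HH$ of Frobenius over $E^\ord$, and so also over $C^\ord$. Lemma \ref{criterion} concludes the proof.
\end{proof}

\begin{lemma}\label{detect}
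Let $B$ be an admissible $K(t)$-local $E$-algebra, and let $A\to B$ be a homotopy ring map commuting with $\psi$. Then the corresponding $E_0$-algebra map $g\colon D_0\to B_0$ commutes with every $P_k$.
\end{lemma}

\begin{proof}
We first establish two injectivity statements.

\begin{claim}\label{inject}
The map $c_B$ and the maps $B_0\otimes\Sub_k\to B_0\otimes\Sub_{(1,\dots,1)}$, which send a flag of length $k$ to its last subgroup, are injective.
\end{claim}

\begin{proofclaim}
The $E_0$-module $B_0$ is the completion of a free module \cite[Th.A.9]{HS}. Its coordinate projections to $E_0$ are jointly injective, remain so after tensoring with $\Sub_k$, and commute with the maps in question. So we may assume that $B=E$.

The ring $\Sub_k$ is $p$-torsion free and becomes \'etale over $E_0[1/p]$. A map out of it is therefore injective once all its geometric points of characteristic zero lift. This proves the second statement, since finite abelian $p$-groups have composition series. It also shows that $\Sub_1$ injects into the ring $E_0[[x]]/([p](x)/x)$, which is regular local. Thus $\Sub_1$ is a domain which is finite over $E_0$, and each of its nonzero ideals meets $E_0$ nontrivially. As $E_0\to E^\ord$ is injective, so is $c$.
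\end{proofclaim}

By the claim and (P2), it suffices to treat $P_1$. By continuity, we need only compare $P_1g$ and $(g\otimes1)P_1$ on $\pi_0(E\otimes A)$. After composing with the injection $c_B$, these become the maps
\[\psi g,\ g\psi\colon\pi_0(E\otimes A)\to B^\ord.\]
They agree on $E_0$, since $B$ and $D$ are $\E_\infty$-$E$-algebras. They agree on $A_0$ by hypothesis. They therefore classify two isomorphisms between the same formal groups of height one. These isomorphisms agree modulo $p$, where $\psi$ is Frobenius, so they are equal by rigidity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The cohomology of isogenies}\label{isog}

It remains to prove Proposition \ref{cohomotopy}, and we return to its notation. By Lemma \ref{detect}, the map $g\colon D_0\to C_0$ commutes with all power operations. In this section \emph{complete} means $\m$-adically complete.

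Let $\Lambda=\bigoplus_k\Lambda_k$ be the associative ring of these operations over $C_0$, so that $\Lambda_k$ is the $C_0$-linear dual of $C_0\otimes\Sub_k$. A $\Lambda$-module is a $C_0$-module $M$ with $P_k$-semilinear maps $M\to M\otimes\Sub_k$ satisfying the unit and composition laws of (P2). Tensor products over $C_0$ of $\Lambda$-modules are $\Lambda$-modules.

The basic example is $\omega=\widetilde C^0(S^2)$, with $\omega^{\otimes j}=\widetilde C^0(S^{2j})$. Choose a generator $u$ of $\widetilde E^0(S^2)$, and define $e_k\in\Sub_k$ by $P_k(u)=e_ku$. This element is the derivative of an isogeny of degree $p^k$, so it divides $p^k$.

\paragraph{(The derivations of $D_0$)}
Over $\Spf C_0$ there is a connected-\'etale sequence
\[0\to\G^0\to\G\to\G^\et\to0,\]
and $\G^\et$ has height $r=n-t$. Since $\overline C$ is split, we can choose $\lambda_1,\dots,\lambda_r\in\FF(C)$ which identify $\G^\et$ with $(\Q_p/\Z_p)^r$. The elements $\ell(\lambda_i)$ form a basis of the summand $\Lie((\G^\et)^\vee)$ of $\T_C$.

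\begin{claim}\label{derivations}
For a complete $C_0$-module $M$, the class (\ref{GM}) gives an isomorphism
\[\Der_{E_0}(D_0,M)\simeq\Lie((\G^\et)^\vee)\otimes\Lie(\G)\otimes M.\]
For $\lambda\in\FF(C)$, the derivation $\partial_\lambda\colon D_0\to\omega$ with class $\ell(\lambda)$ commutes with all $P_k$.
\end{claim}

\begin{proofclaim}
For the first statement we may assume that $M$ is killed by a power of $\m$, and work modulo that power. A derivation is then a lift of $(f,\alpha)$ to the square-zero extension by $M$. By versality, this is a deformation $\xi$ of $\G$ together with a trivialisation of the induced deformation of $\G^0$. Such a trivialisation is a lift of the inclusion $\G^0\to\G$ whose source is the constant deformation. It is unique by rigidity. It exists exactly when $\xi$ maps to zero in $\Lie((\G^0)^\vee)\otimes\Lie(\G)\otimes M$. This proves the first statement.

For the second, apply Lemma \ref{detect} to $B=C^{S^2}$ and the map $g+\partial_\lambda$. By Corollary \ref{canonical} and Lemma \ref{criterion}, we must lift Frobenius to a map $\G_\xi\to\psi^*\G_\xi$ over $B^\ord$. Here $\G_\xi$ is the deformation with class $\xi=\ell(\lambda)\otimes e$, and $e\in\Lie(\G)\otimes\omega$ is the canonical element. Since $\phi$ commutes with $\psi$, there is a lift $\Phi\colon\G\to\psi^*\G$ of Frobenius over $C^\ord$.

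The action of $\psi$ on the $L_{K(1)}C$-cohomology of $\mathbf{CP}^\infty$ is also a lift of Frobenius on the formal group. By rigidity it agrees with $\Phi$. Restricting to $S^2$, we find that $\psi$ acts on $\omega$ by the derivative of $\Phi$. Hence $\psi^*\G_\xi$ has class
\[\xi'=\ell(\psi^*\lambda)\otimes\Phi_*e.\]
Moreover $\psi^*\lambda\circ\Phi=\lambda$, because this holds modulo $p$. Therefore
\[\Phi^*\xi'=\ell(\lambda)\otimes\Phi_*e=\Phi_*\xi,\]
and $\Phi$ lifts to $\G_\xi$. By rigidity, the lift reduces to Frobenius modulo $p$.
\end{proofclaim}

\paragraph{(Dividing the operations)}
Let $B$ be $D$ or one of the $B_a$. Let $d\colon\pi_0B\to\Omega_B$ be the universal $E_0$-derivation into a complete $C_0$-module. Each $\Omega_B$ is the completion of a free module; for $B=D$ this follows from Claim \ref{derivations}.

Extend $d$ linearly over $\Sub_k$. Then $b\mapsto dP_k(b)$ is a derivation into $\Omega_B\otimes\Sub_k$, where $C_0$ acts through $P_k$. This makes $\Omega_B$ a $\Lambda$-module. A derivation into a complete $\Lambda$-module commutes with the $P_k$ exactly when the associated map out of $\Omega_B$ is $\Lambda$-linear. The next claim is a form of Rezk's comparison between additive and indecomposable operations \cite{Rez13}.

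\begin{claim}\label{divide}
The module $N_B=\omega^{-1}\otimes\Omega_B$ has a unique $\Lambda$-module structure for which $\omega\otimes N_B\simeq\Omega_B$ is $\Lambda$-linear. If $B$ is free on generators $x_i$, then $N_B$ is the completion of the free $\Lambda$-module on the elements $u^{-1}dx_i$. In this case, an $E_0$-algebra map $\pi_0B\to C_0$ commuting with the $P_k$ is determined by its values on the $x_i$.
\end{claim}

\begin{proofclaim}
The free algebra on one generator $x$ has for $\pi_0$ the completion of the graded Hopf algebra $H=\bigoplus_mE^\vee_0B\Sigma_m$. By Strickland's theorem \cite[Th.1.1]{Str}, the ring $H$ is polynomial, and its module $Q$ of indecomposables is concentrated in the weights $p^k$. The dual of $Q_{p^k}$ is the module of primitives in $E^0B\Sigma_{p^k}$. This is free of rank one over $\Sub_k$, on the Euler class of the reduced permutation representation.

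That Euler class maps to a unit multiple of $e_k$ in $\Sub_k$, by the Thom isomorphism for the extended powers of $S^2$. The total power of $x$ is the canonical element of $H_{p^k}\otimes E^0B\Sigma_{p^k}$. It follows that the image of $P_k(x)$ in $Q_{p^k}\otimes\Sub_k$ has the form
\[e_k\sum_jq_{k,j}\otimes s_{k,j},\]
where $(q_{k,j})_j$ and $(s_{k,j})_j$ are bases of $Q_{p^k}$ and $\Sub_k$.

Since $P_k$ is additive, $P_k(x)$ is primitive. The isomorphism $\Omega_{H/E_0}\simeq H\otimes Q$ given by invariant forms sends the differential of a primitive element to its class in $Q$. Hence $dP_k(x)$ is divisible by $e_k$, and the coefficients of the elements $e_k^{-1}dP_k(x)$, for all $k\geq0$, form an $H$-basis of $\Omega_{H/E_0}$.

By naturality, $dP_k(b)$ is divisible by $e_k$ for every $b\in\pi_0B$. We may thus define
\[P_k(u^{-1}db)=u^{-1}e_k^{-1}dP_k(b).\]
Uniqueness and the module laws follow because everything is $p$-torsion free and $e_k$ divides $p^k$. The basis just found gives the freeness statement. Finally, the coefficients of the $P_k(x)$ span $Q[1/p]$, so they generate the ring $H[1/p]$. This gives the last assertion, by continuity and since $C_0$ is $p$-torsion free.
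\end{proofclaim}

The space $\Map_E(B_a,C)$ is a product of copies of $\Omega^\infty C$, indexed by the generators of $B_a$. By the last assertion of Claim \ref{divide}, the subspace $Y^a$ is exactly one of its components. Its odd homotopy groups vanish.

An element of $\pi_{2j+2}Y^a$ gives a map $B_a\to C^{S^{2j+2}}$, hence a derivation into $\omega^{\otimes(j+1)}$ commuting with the $P_k$. Since all the modules involved are $p$-torsion free, such derivations correspond to $\Lambda$-linear maps $N_{B_a}\to\omega^{\otimes j}$. Evaluating on generators, we find that this gives an isomorphism of cosimplicial groups
\begin{equation}\label{homotopy}
\pi_{2j+2}Y^\bullet\simeq\Hom_\Lambda(N_{B_\bullet},\omega^{\otimes j}),\qquad j\geq0.
\end{equation}
Similarly, by Claim \ref{derivations} the derivations $\partial_{\lambda_i}$ define an isomorphism of $\Lambda$-modules
\begin{equation}\label{unitroot}
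N_D\simeq C_0^{\oplus r}.
\end{equation}

\paragraph{(A bar complex)}
For $\Lambda$-modules $N$ and $M$, with $M$ complete, consider the bar complex with terms
\[\CC^m(N,M)=\Hom_{C_0}(\Lambda^{\otimes_{C_0}m}\otimes_{C_0}N,M)=\prod_{\underline k}\Hom_{C_0}(N,M\otimes\Sub_{\underline k}).\]
Here $\underline k$ runs over $\mathbf{N}^m$, and $C_0$ acts on $M\otimes\Sub_{\underline k}$ through the iterated power operation. These modules are complete for this action, so $\CC^\bullet(N,M)$ is unchanged when $N$ is completed. For free $N$, the bar complex is a resolution of $\Hom_\Lambda(N,M)$. By Claim \ref{divide}, the same is true for $N=N_{B_a}$.

Next, for any complete $C_0$-module $M'$, the cosimplicial group $\Hom_{C_0}(N_{B_\bullet},M')$ is a resolution of $\Hom_{C_0}(N_D,M')$. To see this, note that a regular sequence generating $\m$ is regular on $D_0$ and on each $\pi_0B_a$. So $\pi_0B_\bullet/\m$ is a resolution of $D_0/\m$ by polynomial $\F_p$-algebras. The ring $D_0/\m$ is ind-\'etale over a smooth algebra over a perfect field, so its cotangent complex over $\F_p$ is a projective module in degree zero. This proves the assertion when $\m M'=0$. The general case follows by d\'evissage and passage to the limit, as the modules $N_B$ are completions of free modules.

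The double complex $\CC^\bullet(N_{B_\bullet},\omega^{\otimes j})$, together with (\ref{homotopy}) and (\ref{unitroot}), now gives
\begin{equation}\label{double}
H^s(\pi_{2j+2}Y^\bullet)\simeq H^s\big(\CC^\bullet(C_0,\omega^{\otimes j})\big)^{\oplus r}.
\end{equation}

\paragraph{(The Frobenius homotopy)}
The right-hand side of (\ref{double}) can be calculated at all heights at once.

\begin{claim}\label{frobenius}
The complex $\CC^\bullet(C_0,\omega^{\otimes j}/p)$ is acyclic for $j\geq1$. For $j=0$, it is quasi-isomorphic to the two-term complex $F-1\colon\overline C\to\overline C$, where $F$ is the $p$th power map.
\end{claim}

\begin{proofclaim}
For a discrete $\F_p$-algebra $T$, define a category $\mathcal I(T)$ as follows. Its objects are the continuous ring maps $x\colon C_0\to T$. A morphism of degree $p^k$ out of $x$ is an extension of $x$ to $C_0\otimes\Sub_k$, that is, a subgroup of $x^*\widehat\G$ of order $p^k$. Its target $y$ is the composite of this extension with $P_k$. By (P2), it comes with an isogeny $x^*\widehat\G\to y^*\widehat\G$, and composition of morphisms is composition of isogenies.

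By the Yoneda lemma, an element of $\CC^m(C_0,\omega^{\otimes j}/p)$ is a rule $\sigma$, natural in $T$, which assigns to each chain $x_0\to\dots\to x_m$ an element of $x_0^*\omega^{\otimes j}$. The differential is the usual one for the cochains of a category. Morphisms act on the coefficients by pulling back invariant forms.

The Frobenius of $T$ induces an endofunctor $x\mapsto x^{(p)}$ of $\mathcal I(T)$. By (P3), the kernel of the relative Frobenius of $x^*\widehat\G$ is a morphism
\[\varphi_x\colon x\to x^{(p)}.\]
This is a natural transformation. Indeed, the relative Frobenius commutes with every isogeny, and morphisms out of $x$ are determined by their kernels. The prism operator
\[(h\sigma)(x_0\to\dots\to x_{m-1})=\sum_{i=0}^{m-1}(-1)^i\,\sigma\big(x_0\to\dots\to x_i\xrightarrow{\varphi}x_i^{(p)}\to\dots\to x_{m-1}^{(p)}\big)\]
is therefore a chain homotopy between the identity and the map $\Theta$ given by
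\[(\Theta\sigma)(x_0\to\dots\to x_m)=\varphi_{x_0}^*\,\sigma\big(x_0^{(p)}\to\dots\to x_m^{(p)}\big).\]
Frobenius has derivative zero. So $\Theta=0$ for $j\geq1$, and the complex is acyclic.

For $j=0$, naturality in $T$ gives $\Theta\sigma=\sigma^p$. Consider the subcategory whose objects kill $\m$ and whose morphisms are the iterates of $\varphi$. Restriction to this subcategory is a surjection of complexes. Its target is the standard complex of the monoid $\mathbf N$ acting on $\overline C$ through $F$, which is quasi-isomorphic to $F-1\colon\overline C\to\overline C$. Its kernel $J^\bullet$ is given by
\[J^m=\prod_{\underline k}\m_{\underline k}\cdot(C_0/p\otimes\Sub_{\underline k}),\]
where $\m_{\underline k}$ is the maximal ideal of $\Sub_{\underline k}$.

The subcategory is stable under $(-)^{(p)}$ and contains the morphisms $\varphi_x$, so $h$ preserves $J^\bullet$. Thus $\Theta-1$ is null-homotopic on $J^\bullet$. But it is also bijective there, by completeness, with inverse $-\sum_{i\geq0}\Theta^i$. Hence $J^\bullet$ is acyclic.
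\end{proofclaim}

\begin{proof}[Proof of Proposition \ref{cohomotopy}]
We have already described the spaces $Y^a$. The complexes $\CC^\bullet(C_0,\omega^{\otimes j})$ are termwise $p$-complete and $p$-torsion free. By Claim \ref{frobenius}, they are acyclic for $j\geq1$.

Since $\overline C$ is split, $F-1$ is surjective on it. Its kernel is the ring of locally constant $\F_p$-valued functions on $\Spec\overline C$. So for $j=0$ the cohomology is concentrated in degree zero. This group is $p$-complete and $p$-torsion free, and its reduction modulo $p$ is the ring of functions just described. By (\ref{double}), this proves the vanishing statement.

The group $H^0(\pi_2Y^\bullet)$ consists of the $E_0$-derivations $D_0\to\omega$ commuting with the $P_k$. By Claim \ref{derivations}, the map $\delta$ is injective on it, and $\ell$ factors as $\delta$ composed with the map $\lambda\mapsto\partial_\lambda$. The $\lambda_i$ identify $\FF(C)$ with the continuous $\Z_p^r$-valued functions on $\Spec\overline C$. Under (\ref{unitroot}), the map $\lambda\mapsto\partial_\lambda$ is thus the identity modulo $p$. Its source and target are $p$-complete and $p$-torsion free, so it is an isomorphism.
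\end{proof}

This completes the proofs of Theorems \ref{A} and \ref{C}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Counting realisations}\label{count}

Let $(X,\G)$ be a full versal family with $X$ a formal scheme. The sequence (\ref{AS}) and derived Nakayama have two immediate consequences.
\begin{enumerate}
\item[(a)] If $H^i(X_0,\T)=0$ for $i\geq2$, then $H^3(X_0,\FF)=0$, so $\ZZ(X)$ is connected.
\item[(b)] If $H^i(X_0,\T)=0$ for $i\geq3$, then $H^4(X_0,\FF)=0$ and
\[H^3(X_0,\FF)/p\simeq H^3(X_0,\FF_1)\simeq\coker\big(F-1\colon H^2(X_0,\T)\to H^2(X_0,\T)\big).\]
\end{enumerate}
Part (a) applies whenever $X$ is affine or $n\leq2$. Our exotic realisations come from part (b) and local cohomology.

\begin{lemma}\label{local}
Let $(Q,\n)$ be the local ring at a closed point of an integral $\F_p$-variety of dimension $d\geq1$. Let $M$ be a nonzero finitely generated torsion-free $Q$-module, with a $p$-linear endomorphism $F$ whose linearisation is generically invertible. Then $F-1$ has infinite cokernel on $H=H^d_\n(M)$.
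\end{lemma}

\begin{proof}
The module $H$ is Artinian and nonzero, and each nonzero $c\in\n$ acts surjectively on it. In particular, $H$ is infinite. For each $m$, the $Q$-linear map $F^m\colon M\to F^m_*M$ is generically injective, hence generically split. So multiplication by some nonzero $c\in\n$ factors through it, and $F^m(H)$ is infinite.

By the theorem of Hartshorne--Speiser and Lyubeznik \cite[Pr.4.4]{Lyu}, the kernels of the $F^m$ on $H$ stabilise. The quotient $H'$ of $H$ by their union is thus an infinite Artinian module on which $F$ is injective. It suffices to treat $H'$.

Let $H_e\subseteq H'$ be the annihilator of the Frobenius power $\n^{[p^e]}$. These are finite groups which exhaust $H'$. Since $F$ is injective, $Fh\in H_{e+1}$ if and only if $h\in H_e$.

For $e\geq1$, we claim that $(F-1)h\in H_e$ implies $h\in H_{e-1}$. Otherwise the least $b$ with $h\in H_b$ satisfies $b\geq e$. Then $Fh\in H_b$, so $h\in H_{b-1}$, a contradiction. The cokernel of $F-1$ therefore has at least $|H_e|/|H_{e-1}|$ elements.

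If this cokernel were finite, the length of $H_e$ would grow at most linearly in $e$. However, $H_e$ contains the annihilator of $\n^{p^e}$. The latter has length at least $p^e$, since the socle series of $H'$ is strictly increasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We use the following known properties of these Shimura varieties.
\begin{itemize}
\item The formal scheme $X$ is smooth and quasi-projective over $\Z_p$, of relative dimension $n-1$. It carries a versal family of height $n$, and $\TAF$ is defined as $\Gamma(X,\Otop)$ \cite[\S6--8]{BL}.
\item This family is full. Indeed, the locus of height $n$ is nonempty \cite[\S14]{BL} and is stable under the Hecke action away from $p$. That action is transitive on geometric components in characteristic zero \cite[Lm.2.2.5]{Kis}, and these correspond to the geometric components of $X_0$ \cite[\S6.4.1]{Lan}.
\item For $n\geq3$ the hermitian space is isotropic, so the Shimura variety has cusps. Each component of $X_0$ is then the complement of a finite nonempty set in a normal projective variety. One takes the normalisation of its closure in the minimal compactification; see \cite[Ths.6.4.1.1 \& 7.2.4.1]{Lan}.
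\end{itemize}
We also use Lichtenbaum's theorem that an irreducible $d$-dimensional variety which is not proper has no coherent cohomology in degree $d$ \cite{Kle}. For $n\leq3$, it follows that $H^i(X_0,\T)=0$ for $i\geq2$. Part 1 is therefore a case of (a).

For $n=4$, the same theorem shows that (b) applies. Write a component of $X_0$ as $Y=\overline Y\setminus Z$ as above, with inclusion $j\colon Y\to\overline Y$. The sheaf $j_*\T$ is coherent and torsion-free, and inherits the operator $F$. There is an $F$-equivariant exact sequence
\[H^2(Y,\T)\to H^3_Z(\overline Y,j_*\T)\to H^3(\overline Y,j_*\T),\]
whose last term is finite. The ordinary locus is dense, so Lemma \ref{local} shows that $F-1$ has infinite cokernel on the middle term. The same then holds for the first term. By (b), the group $H^3(X_0,\FF)$ is infinite, and part 2 follows from Theorem \ref{A}.

For part 3, choose a connected affine open $W\subseteq X_0$ containing a point $x$ of height $n$ and a closed ordinary point $y$. Choose functions $g_1,\dots,g_{n-1}$ on $W$ which form a regular system of parameters at $y$, with $g_1(x)\neq0$. The open set $Y=W\setminus V(g_1,g_2,g_3)$ is connected and contains $x$, so it is the special fibre of a full family. It is covered by three affines, so (b) applies.

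Let $(Q,\n)$ be the quotient of the local ring at $y$ by $g_4,\dots,g_{n-1}$. Then
\[H^2(Y,\T)=\operatorname*{colim}_a\T(W)/(g_1^a,g_2^a,g_3^a)\longrightarrow H^3_\n(\T\otimes Q)\]
is an $F$-equivariant surjection. Lemma \ref{local} and Theorem \ref{A} again give infinitely many realisations.
\end{proof}

\begin{remark}
The exotic realisations are not merely $\Otop$ with a different identification of its formal group. For connected $X$, the automorphism group of $\widehat\G$ is $\Z_p^\times$, as one sees on the dense ordinary locus. These automorphisms lift to the Adams operations on $\Otop$ \cite{Dav20}. So a nonzero class in $H^3(X_0,\FF)$ defines a sheaf of $\E_\infty$-rings which admits no equivalence with $\Otop$ inducing the identity of $\OO_X$.
\end{remark}

\begin{remark}
All of our statements are $p$-complete, and they do not treat the cusps, across which $\G$ does not extend. For the whole Shimura variety at heights $n\geq5$, Theorem \ref{A} reduces uniqueness to the vanishing of $H^3(X_0,\FF)$. We have not calculated this group. By (\ref{AS}), doing so is a question about the Hasse--Witt operator on the cohomology of the automorphic vector bundle $\T$.
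\end{remark}

\begin{thebibliography}{BCSY}
\addcontentsline{toc}{section}{References}

\bibitem[AHS]{AHS} M.~Ando, M.~J.~Hopkins, and N.~P.~Strickland, \emph{The sigma orientation is an $H_\infty$ map}, Amer. J. Math. 126 (2004).

\bibitem[Bal]{Bal} W.~Balderrama, \emph{Algebraic theories of power operations}, arXiv:2108.06802.

\bibitem[BCSY]{BCSY} T.~Barthel, S.~Carmeli, T.~M.~Schlank, and L.~Yanovski, \emph{The chromatic Fourier transform}, Forum Math. Pi 12 (2024).

\bibitem[Beh]{Beh} M.~Behrens, \emph{The construction of tmf}, in Topological modular forms, Math. Surveys Monogr. 201, AMS, 2014.

\bibitem[BL]{BL} M.~Behrens and T.~Lawson, \emph{Topological automorphic forms}, Mem. Amer. Math. Soc. 204 (2010).

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{The pro-\'etale topology for schemes}, Ast\'erisque 369 (2015).

\bibitem[BSY]{BSY} R.~Burklund, T.~M.~Schlank, and A.~Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

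\bibitem[Dav20]{Dav20} J.~M.~Davies, \emph{On Lurie's theorem and applications}, arXiv:2007.00482.

\bibitem[Dav21]{Dav21} J.~M.~Davies, \emph{Elliptic cohomology is unique up to homotopy}, arXiv preprint, June 2021.

\bibitem[Dav23]{Dav23} J.~M.~Davies, \emph{Uniqueness of real ring spectra up to higher homotopy}, arXiv:2305.02173.

\bibitem[Ell2]{Ell2} J.~Lurie, \emph{Elliptic cohomology II: Orientations}, 2018.

\bibitem[GH]{GH} P.~G.~Goerss and M.~J.~Hopkins, \emph{Moduli spaces of commutative ring spectra}, in Structured ring spectra, LMS Lecture Note Ser. 315, 2004.

\bibitem[Goe]{Goe} P.~G.~Goerss, \emph{Topological modular forms (after Hopkins, Miller, and Lurie)}, S\'eminaire Bourbaki, arXiv:0910.5130.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[HS]{HS} M.~Hovey and N.~P.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999).

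\bibitem[HTT]{HTT} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, 2009.

\bibitem[Kat]{Katz} N.~Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868, 1981.

\bibitem[Kis]{Kis} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Kle]{Kle} S.~L.~Kleiman, \emph{On the vanishing of $H^n(X,F)$ for an $n$-dimensional variety}, Proc. Amer. Math. Soc. 18 (1967).

\bibitem[Lan]{Lan} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, LMS Monogr. 36, Princeton University Press, 2013.

\bibitem[Law08]{Law08} T.~Lawson, \emph{An overview of abelian varieties in homotopy theory}, arXiv:0810.0507.

\bibitem[Law10]{Law10} T.~Lawson, \emph{Structured ring spectra and displays}, Geom. Topol. 14 (2010).

\bibitem[LN]{LN} T.~Lawson and N.~Naumann, \emph{Commutativity conditions for truncated Brown--Peterson spectra of height 2}, J. Topol. 5 (2012).

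\bibitem[Lyu]{Lyu} G.~Lyubeznik, \emph{$F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$}, J. Reine Angew. Math. 491 (1997).

\bibitem[Mes]{Mes} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, 1972.

\bibitem[Rez09]{Rez09} C.~Rezk, \emph{The congruence criterion for power operations in Morava $E$-theory}, Homology Homotopy Appl. 11 (2009).

\bibitem[Rez13]{Rez13} C.~Rezk, \emph{Power operations in Morava $E$-theory: structure and calculations}, draft, 2013.

\bibitem[Sta]{Stacks} The Stacks project authors, \emph{The Stacks project}.

\bibitem[Str]{Str} N.~P.~Strickland, \emph{Morava $E$-theory of symmetric groups}, Topology 37 (1998); correction, Topology 38 (1999).

\end{thebibliography}
\end{document}
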